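\documentclass{article}

\usepackage{amsfonts,amssymb,amsmath}

\def\R{\mathbb{R}}
\def\ep{\varepsilon}
\def\osc{\mathop{\rm osc}}

\begin{document}
\title{Entire Solutions of Fully Nonlinear Elliptic Equations in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract.} Bernstein's theorem on entire saddle graphs extends to all elliptic equations $F(D^2u)=0$ in dimension 3, however degenerate: a bounded uniformly continuous entire solution is a function of two variables. In dimension 4 this is false.

\section{Introduction}

This paper concerns the equation
\begin{equation}F(D^2u)=0\end{equation}
in $\R^n$, mainly for $n=3$. The function $F$ is continuous on the symmetric $n\times n$ matrices, and we call it {\it elliptic} if
\begin{equation}F(X)<F(Y)\quad\mbox{whenever $Y-X$ is positive definite.}\end{equation}
No convexity, smoothness or uniform ellipticity is required. For instance, (2) allows $u_{11}=0$, the equation $\lambda_2(D^2u)=0$ for the middle eigenvalue, and every Isaacs equation $\inf_\alpha\sup_\beta{\rm tr}(A_{\alpha\beta}D^2u)=0$ with $A_{\alpha\beta}\ge0$, ${\rm tr}A_{\alpha\beta}=1$. These examples are {\it homogeneous}: $F(tX)=tF(X)$ for $t>0$. A {\it solution} is a continuous viscosity solution [CIL]. Thus $F(D^2\varphi)\ge0$ at the local maxima, and $F(D^2\varphi)\le0$ at the local minima, of $u-\varphi$ for $\varphi\in C^2$.

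A basic problem about (1) is to find the dimensions in which ellipticity alone, with no structure on $F$, constrains the solutions. For uniformly elliptic $F$ the solutions are classical when $n=2$ [N], and $C^{1,\alpha}$ in general [CC]. Nonclassical solutions were found in dimension 12 by Nadirashvili and Vl\u adu\c t [NV1], then in dimension 5 [NTV], and recently in dimension 4 [K]. The rigidity results in dimensions 3 and 4 concern homogeneous functions. They include Alexandrov's theorem [A], its nonanalytic version [HNY], and the paper [NV2] on order 2 solutions in $\R^4$, which was our starting point.

In the plane there is a rigidity theorem that needs neither homogeneity of $u$ nor uniform ellipticity. Call a function {\it cylindrical} if it is constant on all lines of some direction. Bernstein's theorem [B], whose proof was completed in [H], [M], says that an entire function on $\R^2$ with $\det D^2u\le0$ and $u=o(|x|)$ is cylindrical; see [AV] for continuous functions. For linear equations with variable coefficients nothing of this kind survives in $\R^3$. Building on Safonov's example [S], Caneti [C] constructs a nonconstant entire solution of a uniformly elliptic equation whose gradient tends to zero at infinity. Liouville theorems for particular degenerate operators can be found in [BGL].

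We show that for the equations (1) Bernstein's theorem holds in exactly one more dimension.

\medskip
{\bf Theorem 1.} {\it Let $F$ be elliptic. Every bounded uniformly continuous solution of $F(D^2u)=0$ in $\R^3$ is cylindrical.}

\medskip
In particular, no elliptic equation (1) in $\R^3$ has a triply periodic solution that depends on all three variables. For homogeneous $F$ we reach Bernstein's growth condition.

\medskip
{\bf Theorem 2.} {\it Let $F$ be elliptic and homogeneous. Every uniformly continuous solution in $\R^3$ with $u=o(|x|)$ is cylindrical.}

\medskip
Theorem 2 rests on a local result: in dimension 3 a homogeneous equation without an interior gradient estimate must constrain its solutions on lines or on planes. Following [HL], call a continuous function $v$ {\it subaffine} if $v\le\ell$ on $\partial D$ implies $v\le\ell$ in $D$, for all affine $\ell$ and all relatively compact open subsets $D$ of its domain. On an interval this means convex. We call $v$ {\it saddle} if both $v$ and $-v$ are subaffine.

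\medskip
{\bf Theorem 3.} {\it Let $F$ be elliptic and homogeneous, $n=3$. At least one of the following holds.

{\rm (i)} There is $C$ such that every solution in a ball $B_R$ is Lipschitz in $B_{R/2}$ with constant $CR^{-1}\osc_{B_R}u$.

{\rm (ii)} $F$ vanishes at a semidefinite matrix of rank two. Along the direction of its kernel, all solutions are convex or all solutions are concave.

{\rm (iii)} $F(\pm p\otimes p)=0$ for some $p\ne0$. All solutions are saddle on the planes orthogonal to $p$.}

\medskip
Interior H\"older and Lipschitz estimates for weighted sums of eigenvalues were obtained in [FV], [V]. In dimension 3 Theorem 3 decides the question for all homogeneous Hessian equations.

\medskip
{\bf Corollary 1.} {\it Let $n=3$, and let $F$ be elliptic, homogeneous and invariant under rotations. The estimate {\rm (i)} holds if and only if the zero set of $F$ differs from $\{\lambda_2=0\}$.}

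\medskip
Theorem 1 also has a local form, in which the radius does not depend on the equation.

\medskip
{\bf Corollary 2.} {\it For every modulus of continuity $\omega$ and every $\eta>0$ there is $R$ with the following property. If $u$ solves an elliptic equation $(1)$ in $B_R\subset\R^3$, $|u|\le1$, and $u$ has modulus $\omega$, then on $B_1$ it differs by at most $\eta$ from a cylindrical function.}

\medskip
Simple examples mark the limits of these results. Any function of $x_2,x_3$ solves $u_{11}=0$, so the conclusion of Theorem 1 cannot be improved. Adding $x_1$ to such a function shows that $o(|x|)$ cannot be replaced by $O(|x|)$. Next, let $\chi_2,\dots,\chi_n$ be nonzero smooth $2\pi$-periodic functions with disjoint supports, and put
$$u=\sum_{j=2}^n\chi_j(x_1)\cos x_j .$$
This function is periodic and not cylindrical. For $n\ge4$ it solves the homogeneous elliptic equation ${\rm median}(u_{22},u_{33},u_{44})=0$, so Theorems 1 and 2 fail in every dimension $n\ge4$. For $n=3$ it solves $a(x_1)u_{22}+(1-a(x_1))u_{33}=0$ with a smooth $0\le a\le1$, so $F$ must be independent of $x$.

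These theorems do not decide whether solutions of uniformly elliptic equations in $\R^3$ are classical. For a fixed uniformly elliptic $F$ they reduce to known facts; what is new is that no ellipticity constant enters. We do not know whether uniform continuity can be dropped.

We use ellipticity through one fact, which also underlies the constructions in [NV1]: two zeros of $F$ never differ by a definite matrix. Doubling of variables, in the manner of Ishii and Lions [IL], produces zeros of $F$ with two known null directions after completing a square. In dimension 3 only one direction is left, and the zeros can be classified. Section 2 contains the lemmas, and the theorems are proved in Section 3.

\section{Preliminary results}

From now on $n=3$. We write $X(\xi)=\langle X\xi,\xi\rangle$ and $p^2=p\otimes p$. For a unit vector $\zeta$ put $\Pi_\zeta=I-\zeta^2$. By (2) and continuity, $X\le Y$ implies $F(X)\le F(Y)$. The function $-u$ solves the elliptic equation with operator $-F(-X)$, which allows us to reverse signs.

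We shall use the following case of the theorem on sums [CIL, Theorem 3.2]. Let $u$ be a solution, and let $u(x)-u(y)-\phi(x-y)-\psi(x)$ have a local maximum at a point $(x,y)$ near which the last two terms are $C^2$. Put $A=D^2\phi(x-y)$. Then for each $\mu>0$ there are symmetric $X,Y$ such that
\begin{equation}\begin{gathered}
F(X+D^2\psi(x))\ge0\ge F(Y),\qquad X,\,-Y\ge-(\mu^{-1}+2\|A\|)I,\\
X(\xi)-Y(\eta)\le(A+2\mu A^2)(\xi-\eta)\quad\mbox{for all }\xi,\eta .
\end{gathered}\end{equation}

We also need three elementary properties of subaffine functions.

\smallskip
(a) A supremum of subaffine functions is subaffine if it is continuous.

(b) Let $v$ be subaffine on an open subset $G$ of a plane, and let $\ell$ be affine. Let $\Omega$ be a union of components of $\{v>\ell\}$ with $\overline\Omega\subset G$. Then $f=(v-\ell){\bf 1}_\Omega$ is subaffine on the whole plane. Indeed, an affine function that majorizes $f$ on $\partial D$ is nonnegative in $D$, and so it majorizes $v-\ell$ on $\partial(D\cap\Omega)$.

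(c) If $v$ is not subaffine, then $\max_{\overline D}(v-q)>\max_{\partial D}(v-q)$ for some $D$ and some quadratic $q$ with $D^2q<0$. One takes $q=\ell-\ep|x|^2$.

\smallskip
For bounded uniformly continuous $u$ and $c>0$ set
$$u^c(x)=\max_y\Big(u(y)-\frac c2|x-y|^2\Big).$$
This function has the same supremum and the same modulus of continuity as $u$.

\medskip
{\bf Lemma 1.} {\it Let $u$ be a solution, and let $F(P)=0$, where $P\ge0$ has rank $1$ or $2$ and kernel $N$.

$1)$ If $u$ is entire, bounded and uniformly continuous, and $c$ is less than the positive eigenvalues of $P$, then $u^c$ is subaffine on each translate of $N$.

$2)$ If $F$ is homogeneous, then $u$ is subaffine on each translate of $N$.}

\medskip
{\em Proof.} 1) The function $u^c$ is a supremum of translates of
$$v(x)=\max_{y\perp N}\Big(u(x+y)-\frac c2|y|^2\Big)$$
minus constants, so by (a) it is enough to consider $v$. Suppose that $v-q$ has a local maximum on a translate $N'$ of $N$, with $D^2q<0$. Then
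\begin{equation}u(x+y)-q(x)-\frac c2|y|^2,\qquad x\in N',\ y\perp N,\end{equation}
has a local maximum in $\R^3$. Hence $F(D^2q\oplus cI)\ge0$. But $D^2q\oplus cI<P$, which contradicts (2).

2) Suppose not. Take $D,q$ as in (c) and maximize (4) over $x\in\overline D$, $|y|\le r$, with $r$ small. For large $c$ the maximum is interior, so $F(D^2q\oplus cI)\ge0$. But $D^2q\oplus cI<tP$ for large $t$, and $F(tP)=0$. The lemma follows.

\medskip
The next two lemmas adapt the classical proof of Bernstein's theorem [B], [H], [M] to a pair of functions.

\medskip
{\bf Lemma 2.} {\it Let $f\ge0$, $f\not\equiv0$, be subaffine on the plane with coordinates $(s,t)$. Suppose that for each $\ep>0$ there is $C_\ep$ such that $f+|t|\le\ep|s|+C_\ep$ on $\{f>0\}$. Then $f$ attains its maximum at every point of some line $t=t_0$.}

\medskip
{\em Proof.} Let $M(s)=\max_tf(s,t)$. Comparison of $f$ with affine functions of $s$ on tall rectangles shows that $M$ is convex. Since $M=o(|s|)$, it is a positive constant. Let $Z=\{f=M\}$.

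For any bounded open $D$, the set $Z\cap D$ lies in the convex hull of $Z\cap\partial D$. Otherwise some affine $\ell$ is positive at a point of $Z\cap D$ and negative on $Z\cap\partial D$. For small $\ep$ the inequality $f\le M-\ep\ell$ then holds on $\partial D$ and fails in $D$.

Suppose that two sides of a triangle avoid $Z$, and prolong them slightly beyond the third side. By the preceding paragraph the enlarged open triangle avoids $Z$, and so the original third side does too. Polygonal paths in $\R^2\setminus Z$ can therefore be shortened to segments, so the components of $\R^2\setminus Z$ are convex. One of them contains all the cones $\{t>\ep|s|+C_\ep\}$. It is not the whole plane, hence it is a half-plane $\{t>t_0\}$. Its boundary lies in $Z$.

\medskip
{\bf Lemma 3.} {\it Let $v$ and $-w$ be subaffine on $\R^2$ and $o(|x|)$ at infinity, and let $v-w\le g$ for a constant $g$. Then there is a direction such that $\sup_Lv-\inf_Lw\le g$ on every line $L$ of this direction.}

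\medskip
{\em Proof.} Call a direction bad if $v(b)-w(c)>g$ for two points $b,c$ of a line with this direction. We claim that for a bad direction there are an affine function $\ell$, nonconstant in that direction, and a level line $L$ of $\ell$, such that $v$ is constant on $L$ and $v-\ell$ has a local maximum at every point of $L$.

The claim proves the lemma, since the direction of $L$ cannot be bad. If it were, we would get a second pair $\ell',L'$ with $\ell'$ nonconstant on $L$. Then $v-\ell'$ would be a nonconstant affine function on $L$ with a local maximum at the point $L\cap L'$.

To prove the claim choose an affine $\ell_0$ with
$$w(c)+g<\ell_0(c)<\ell_0(b)<v(b).$$
Since $v=o(|x|)$, there is a point $a$ on the line through $b,c$, beyond $c$, with $v(a)>\ell_0(a)$. Let $k\not\equiv0$ be an affine function vanishing on this line. Put $\ell_r=\ell_0+rk$ and $U_r=\{v>\ell_r\}$, so that $a,b\in U_r$ and $c\notin U_r$.

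No loop in $U_r$ winds around $c$. Indeed, the subaffine function $\ell_r-g-w$ is negative on such a loop and positive at $c$. For odd $j$ let $I_j$ be the set of $r$ for which some path in $U_r$ from $a$ to $b$ turns around $c$ by the angle $j\pi$. The sets $I_j$ are open and pairwise disjoint. Each of the two half-circles with diameter $[a,b]$ lies in $U_r$ when $r$ is large and of the appropriate sign. Thus $I_1$ and $I_{-1}$ are nonempty, and the sets $I_j$ do not cover $\R$. Fix $r$ for which $U_r$ is disconnected, and put $\ell=\ell_r$.

Let $|v|\le\ep|x|+C_\ep$. For small $\ep$ the convex sets $\{\ell<-\ep|x|-C_\ep\}$ meet one another, so they lie in a single component of $U_r$. On any other component $\Omega$ we have $|\ell|\le\ep|x|+C_\ep$. By (b), Lemma 2 applies to $(v-\ell){\bf 1}_\Omega$ with $t=\ell$, and gives the line $L$.

\medskip
The next lemma is the main use of the dimension. For a unit vector $e$ consider the following two properties of $F$.

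\smallskip
$({\rm L}_e)$\quad $F(\pm p^2)=0$ for some vector $p$ with $\langle p,e\rangle\ne0$.

\smallskip
$({\rm D}_e)$\quad There are unit vectors $\zeta\ne\pm e$ and $\nu\perp e,\zeta$, and a number $s\ne0$, such that $F(s\nu^2+\ep\Pi_\zeta)=0$ for all sufficiently small $|\ep|$.

\medskip
{\bf Lemma 4.} {\it Let $a,\kappa>0$, $B\ge0$, $Be=0$. Suppose that $F(X)\ge0\ge F(Y)$ and
\begin{equation}X(\xi)+B(\xi)-Y(\eta)\le a|\Pi_e(\xi-\eta)|^2-\kappa\langle\xi-\eta,e\rangle^2\end{equation}
for all $\xi,\eta\in\R^3$. Then either $({\rm D}_e)$ holds, or $B=0$ and $({\rm L}_e)$ holds.}

\medskip
{\em Proof.} Taking $\xi=\eta$ we get $Y-X\ge B\ge0$. Hence $F(H)=0$ whenever $X\le H\le Y$. By (2) there is a unit vector $\zeta$ with $(Y-X)\zeta=0$, and then $B\zeta=0$. The difference of the two sides of (5) is a nonnegative quadratic form vanishing at $(\zeta,\zeta)$. Its gradient vanishes there too, which gives
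$$X\zeta=Y\zeta=0.$$
Also $X(e)\le-\kappa$ and $Y(e)\ge\kappa$ by (5), so $\zeta\ne\pm e$. Let $\nu$ be a unit vector orthogonal to $e$ and $\zeta$, and put $p=Xe/\sqrt{-X(e)}$, $q=Ye/\sqrt{Y(e)}$. These two vectors are orthogonal to $\zeta$, and neither is orthogonal to $e$. The matrices $X+p^2$, $Y-q^2$ and $B$ annihilate both $e$ and $\zeta$. Therefore
$$X=\alpha\nu^2-p^2,\qquad Y=\beta\nu^2+q^2,\qquad B=b\nu^2,\quad b\ge0 .$$
Choose $\sigma,\tau$ with $\nu+\sigma e\perp p$ and $\nu+\tau e\perp q$. For $\xi=r(\nu+\sigma e)$, $\eta=\nu+\tau e$ the inequality (5) becomes
\begin{equation}(\alpha+b)r^2-\beta\le a(r-1)^2-\kappa(r\sigma-\tau)^2 .\end{equation}
With $r=1$ this gives $\beta-\alpha\ge b+\kappa(\sigma-\tau)^2$.

If $\alpha<\beta$, take $s\in(\alpha,\beta)$, $s\ne0$. Both $s\nu^2-X$ and $Y-s\nu^2$ are positive definite on $\zeta^\perp$, and $({\rm D}_e)$ follows.

If $\alpha=\beta$, then $b=0$ and $\sigma=\tau$, so $p$ and $q$ are parallel. Now (6) gives $\alpha(r^2-1)\le a(r-1)^2$ for all $r$, whence $\alpha=0$. Thus $X=-p^2$ and $Y=q^2$, and the shorter of $p,q$ satisfies $({\rm L}_e)$.

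\medskip
{\bf Lemma 5.} {\it Let $u$ be a bounded uniformly continuous solution in $\R^3$ which is nonconstant on some line parallel to $e$. Then $({\rm L}_e)$ or $({\rm D}_e)$ holds. If moreover $u$ is constant on some plane parallel to $e$, then $({\rm D}_e)$ holds.}

\medskip
{\em Proof.} Choose $x_0$, $t_0$ and $\theta>0$ with
$$3\gamma:=u(x_0)-u(x_0-t_0e)-\theta|t_0|^{1/2}>0 .$$
Then choose $\Lambda>0$ so large that
\begin{equation}u(x)-u(y)\le\gamma+\Lambda|x-y|^2\quad\mbox{for all }x,y.\end{equation}
Put $\phi(h)=\theta|\langle h,e\rangle|^{1/2}+\Lambda|\Pi_eh|^2$ and
$$\Phi(x,y)=u(x)-u(y)-\phi(x-y)-\psi(x).$$
For the first assertion take $\psi=0$. For the second let $z$ be the signed distance to the plane, with $z(x_0)>0$. In that case restrict $x$ to $\{z\ge0\}$, and take $\psi=\gamma\sqrt{z/z(x_0)}$. In both cases $\sup\Phi\ge2\gamma$.

Along a maximizing sequence $x-y$ is bounded, and in the second case so is $z(x)$. Translate $u$ to keep $x$ bounded, using translations parallel to the plane in the second case, and pass to a locally uniform limit. The limit solves (1), satisfies (7), and in the second case is constant on the plane. So we may assume that $\Phi$ attains its maximum at $(x,y)$, with value at least $2\gamma$.

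By (7), $\langle x-y,e\rangle\ne0$. In the second case also $z(x)>0$. Otherwise $u(x)=u(y^*)$, where $y^*$ is the projection of $y$ to the plane, and $|y-y^*|\le|\Pi_e(x-y)|$; then (7) would give $\Phi\le\gamma$.

Hence (3) applies. The matrix $A$ equals $2\Lambda I$ on $e^\perp$ and has the eigenvector $e$ with a negative eigenvalue. For small $\mu$ the matrices $X+D^2\psi(x)$, $Y$ and $B=-D^2\psi(x)$ satisfy the hypotheses of Lemma 4. In the second case $B\ne0$. This proves both assertions.

\section{Proof of the Theorems}

{\em Proof of Theorem 1.} Suppose that $u$ is not cylindrical. Then Lemma 5 applies to every unit vector $e$. There are two cases.

\medskip
1. {\it $F$ vanishes at a semidefinite matrix of rank two.} We may assume that this matrix is nonnegative. Let $E$ be the set of unit vectors that span the kernel of a nonnegative rank two zero of $F$.

Let $e\in E$, with corresponding matrix $P$. No zero $H\le0$ of $F$ can have $H(e)<0$, since $P-H$ would be positive definite. This excludes $({\rm L}_e)$, and it excludes $({\rm D}_e)$ with $s<0$. So $({\rm D}_e)$ holds with $s>0$, and its vector $\zeta$ again belongs to $E$.

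Starting from $e_0\in E$ and applying this twice, we obtain $e_1,e_2\in E$ with
$$e_i\ne\pm e_{i-1},\qquad\nu_i\perp e_{i-1},e_i,\qquad F(s_i\nu_i^2+\ep\Pi_{e_i})=0$$
for $i=1,2$ and small $|\ep|$. Suppose that $e_0,e_1,e_2$ are coplanar. Then $\nu_1^2=\nu_2^2$, and the matrix
$$(s_1-s_2)\nu_1^2+\ep(\Pi_{e_1}+\Pi_{e_2})$$
is a difference of two zeros of $F$. It is definite for $\ep$ of a suitable sign, which contradicts (2).

Thus $e_0,e_1,e_2$ are linearly independent. By Lemma 1, for small $c$ the bounded function $u^c$ is convex along each of these directions. Hence $u^c\equiv\sup u$. The maximum defining $u^c(x)$ is then attained only at $y=x$, so $u$ is constant, a contradiction.

\medskip
2. {\it $F$ vanishes at no semidefinite matrix of rank two.} Then $({\rm D}_e)$ fails for every $e$, as one sees by taking $\ep$ of the sign of $s$. Lemma 5 now has two consequences:
\begin{equation}\mbox{$u$ is not constant on any plane,}\end{equation}
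and $({\rm L}_e)$ holds for every $e$. By the latter there are linearly independent vectors $p_1,p_2,p_3$ with $F(\pm p_j^2)=0$.

Fix $0<c<\min|p_j|^2$ and put $v=u^c$, $w=-(-u)^c$. By Lemma 1, $v$ and $-w$ are subaffine on every plane orthogonal to one of the $p_j$. Let
$$M=\sup u=\sup v,\qquad m=\inf u=\inf w,\qquad g=\sup(v-w).$$
We have $g<M-m$. Indeed, $v(x)-w(x)$ can approach $M-m$ only if $u$ takes values near $M$ and near $m$ at points approaching each other, and uniform continuity forbids this.

\smallskip
2a). {\it On some plane $\sup v<M$ or $\inf w>m$.} By symmetry assume the former. Let $z$ be the signed distance to this plane, which we call horizontal, and let $V(z)$ be the supremum of $v$ at height $z$. We orient $z$ so that $V(z)>V(0)$ for some $z>0$.

Choose $\ep>0$ so that $V(z)-\ep z$ has a unique maximum point $z^*$ on $[0,\infty)$, and $z^*>0$. This is possible because the sets of maximum points are ordered monotonically in $\ep$, so that all but countably many of them are single points. Put
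$$f=(v-V(0)-\ep z)^+\ \mbox{ for }z\ge0,\qquad f=0\ \mbox{ for }z\le0 .$$
This function is supported in a horizontal slab, and by (b) it is subaffine on the planes orthogonal to each $p_j$.

The vectors $p_j\times\nabla z$ span the horizontal plane. Renumber so that those with $j=1,2$ are independent. By Lemma 2, on each plane orthogonal to $p_1$ the function $f$ attains its maximum along a horizontal line. This line meets every plane orthogonal to $p_2$, and the same holds with the indices exchanged. So all these maxima are equal to $\sup f>0$. All the lines therefore lie at height $z^*$, and they fill the plane $z=z^*$.

Thus $v$ is constant on this plane, and $v-\ep z$ has a local maximum at each of its points $x$. Let $y$ realize the maximum defining $v(x)$. The paraboloid $u(y)-\frac c2|\cdot-y|^2$ touches $v$ from below at $x$, so $c(y-x)=\ep\nabla z$. Consequently $u=V(z^*)+\ep^2/(2c)$ on the whole plane $z=z^*+\ep/c$. This contradicts (8).

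\smallskip
2b). {\it On every plane $\sup v=M$ and $\inf w=m$.} Let $T$ be a plane orthogonal to $p_1$. Lemma 3 gives a direction $d=d(T)$ in $T$ such that
\begin{equation}\sup_Lv-\inf_Lw\le g\end{equation}
for all lines $L\subset T$ parallel to $d$. We show that $d$ does not depend on $T$.

Put $\delta=(M-m-g)/4$. On one of these lines $\inf_Lw<m+\delta$, and then $v<M-3\delta$ on it by (9). On at least one side of this line $v$ exceeds $M-\delta$ somewhere. Let $t$ be the distance to the line, and apply Lemma 2 to the function equal to $(v-M+\delta-\ep t)^+$ on that side and to zero on the other, with $\ep$ small. We get a line in $T$, parallel to $d$, on which $v>M-\delta$. In the same way we get one on which $w<m+\delta$.

Project these two lines to a nearby parallel plane $T'$. By uniform continuity $v>M-2\delta$ on the first projection and $w<m+2\delta$ on the second. A line crossing both violates (9). So $d(T')$ is parallel to $d(T)$, and the direction $d$ is constant.

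Now put $v_1(x)=\sup_tv(x+td)$ and $w_1(x)=\inf_tw(x+td)$. These functions are continuous, and $v_1-w_1\le g$. Choose $j$ with $\langle p_j,d\rangle\ne0$. By (a), Lemma 3 applies to $v_1,w_1$ on a plane orthogonal to $p_j$, and gives a direction $d'$ there. On any plane parallel to $d$ and $d'$ we obtain $\sup v-\inf w\le g<M-m$. This contradicts the assumption 2b), and Theorem 1 is proved.

\bigskip
{\em Proof of Theorem 3.} The statements about solutions in (ii) and (iii) follow from Lemma 1. Suppose that $F$ has neither kind of zero. Since $F(0)=0$, compactness gives $\delta\in(0,1)$ such that for all unit vectors $\zeta,p$
\begin{equation}F(\Pi_\zeta-\delta I)>0>F(\delta I-\Pi_\zeta),\end{equation}
\begin{equation}F(p^2-\delta I)>F(\delta I-p^2).\end{equation}
We prove (i) with $C=L:=C_0\delta^{-6}$, where $C_0$ is a large absolute constant. By scaling let $R=1$ and $\osc u\le1$. Fix $x_0\in B_{1/2}$, put $\omega(t)=t-t^{3/2}/3$, and consider on $B_1\times B_1$ the function
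$$\Phi(x,y)=u(x)-u(y)-L\omega(|x-y|)-16|x-x_0|^2 .$$
It is enough to show that $\Phi\le0$ and then take $x=x_0$.

Suppose that $\sup\Phi>0$. Since $\omega(t)\ge t/2$ on $[0,2]$, wherever $\Phi>0$ we have $|x-x_0|<1/4$ and $0<|x-y|<2/L$. So the maximum is attained at an interior point. There put
$$t=|x-y|,\quad e=\frac{x-y}t,\quad a=\frac Lt,\quad\kappa=\frac L{8\sqrt t},\quad\rho=16\sqrt a,\quad\sigma=\frac{5\rho}\delta .$$
For large $C_0$ we have $\rho\ge32$ and
\begin{equation}\frac\sigma\kappa=\frac{640}{\delta\sqrt L}\le\frac{\delta^2}{24}.\end{equation}
From (3) with $\mu=1/(4a)$ we get $X,Y$ with $F(X+32I)\ge0\ge F(Y)$, $X\ge-6aI$, $Y\le6aI$, and
\begin{equation}X(\xi)-Y(\eta)\le2a|\xi-\eta|^2,\qquad X(\xi)-Y(\xi+\tau e)\le-\kappa\tau^2 .\end{equation}

By (2) there is a unit vector $\zeta$ with $Y(\zeta)-X(\zeta)\le32$. The first inequality in (13), with $\xi=\zeta+h$ and $\eta=\zeta$, gives $2\langle X\zeta,h\rangle\le32+8a|h|^2$ for all $h$. Hence $|X\zeta|\le\rho$, and $\|X-\Pi_\zeta X\Pi_\zeta\|\le2\rho$. The same bounds hold for $Y$.

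If $X\le-(3\rho/\delta)I$ on $\zeta^\perp$, then $X+32I\le(3\rho/\delta)(\delta I-\Pi_\zeta)$, contrary to (10). So $X(\zeta')>-3\rho/\delta$ for some unit vector $\zeta'\perp\zeta$, and $X\ge-\sigma I$ on the plane $T$ spanned by $\zeta,\zeta'$. Similarly $Y\le\sigma I$ on some plane $T'$. Let $p,q$ be unit normals to $T,T'$.

Since $X(e)\le-\kappa<-\sigma$, we have $e\notin T$. Write an arbitrary vector as $\eta=\xi+\tau e$ with $\xi\in T$. Then $|\tau|\ge|\langle p,\eta\rangle|$ and $|\xi|^2\le2|\eta|^2+2\tau^2$. The second inequality in (13) gives $Y(\eta)\ge(\kappa-2\sigma)\tau^2-2\sigma|\eta|^2$. This and the symmetric argument yield
$$Y\ge\frac\kappa2p^2-2\sigma I,\qquad X\le-\frac\kappa2q^2+2\sigma I .$$
Evaluating the first of these on unit vectors of $T'$, we find $\|p^2-q^2\|\le\sqrt{6\sigma/\kappa}\le\delta/2$. By (12) it follows that
$$Y\ge\frac\kappa2(p^2-\delta I),\qquad X+32I\le\frac\kappa2(\delta I-p^2).$$
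Therefore $F(p^2-\delta I)\le0\le F(\delta I-p^2)$. This contradicts (11), and Theorem 3 is proved.

\bigskip
{\em Proof of Theorem 2.} Apply Theorem 3. In case (i), letting $R\to\infty$ shows that $u$ is constant. In case (ii), $u$ is convex or concave and of sublinear growth on all lines of one direction, hence constant on them.

Suppose that (iii) holds and (ii) does not, and let $z$ be the coordinate along $p$. By Lemma 3 with $v=w=u$ and $g=0$, the restriction of $u$ to each plane $z={\rm const}$ is cylindrical. Let $U\subset\R$ be the open set of heights at which this restriction is nonconstant. Its direction of constancy is locally constant on $U$. Indeed, take two parallel lines at the same height on which $u$ has different constant values. By uniform continuity $u$ is nonconstant on any line at a nearby height that crosses their projections.

If $U=\emptyset$ or $U=\R$, the theorem follows. Otherwise we may assume that $(0,b)$ is a component of $U$, where $0<b\le\infty$. In the corresponding slab $u=h(s,z)$ for a linear coordinate $s$, and $h$ is constant on each boundary line of the strip $0<z<b$. The function $h$ is saddle in the open strip. If it were not, (c) would give a semidefinite matrix $H$ of rank two with $H\le0\le F(H)$ or $F(H)\le0\le H$. Then $F(H)=0$, which is case (ii).

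Let $\ell(z)$ be the affine function equal to $h$ on the boundary lines, taken constant if $b=\infty$. Since $h\not\equiv\ell$, we may assume that $h>\ell$ somewhere. For small $\ep>0$ extend $(h-\ell-\ep(1+z))^+$ by zero outside the strip. By (b) and the growth condition, Lemma 2 applies to this function. So $h$ is constant on a line $z=z_0$ with $0<z_0<b$. This contradicts $z_0\in U$, and Theorem 2 is proved.

\bigskip
{\em Proof of Corollary 1.} Every smooth function of one variable solves $\lambda_2(D^2u)=0$, so (i) fails for this equation. Conversely, apply Theorem 3. In case (ii), rotation invariance makes all solutions convex or all solutions concave, and (i) holds. In case (iii), $F$ vanishes on all matrices of rank one. If $\lambda_2(H)>0$, then $H>-p^2$ for a suitable $p$, so $F(H)>0$. Likewise $\lambda_2(H)<0$ implies $F(H)<0$. By continuity the zero set of $F$ is $\{\lambda_2=0\}$.

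\bigskip
{\em Proof of Corollary 2.} An elliptic $F$ that admits a solution has a zero. Hence for each $X$ there is a unique number $G(X)$ with $F(X-G(X)I)=0$. The function $G$ has the sign of $F$, is nondecreasing, and satisfies $G(X+tI)=G(X)+t$. So it is elliptic and 1-Lipschitz, and it has the same solutions as $F$. Testing with $\pm3|x|^2/R^2$ gives $|G(0)|\le6/R^2$.

If the corollary failed, there would be counterexamples $(G_k,u_k)$ with $R_k\to\infty$. A subsequence converges locally uniformly to an elliptic operator and to a bounded uniformly continuous entire solution of the limit equation. By Theorem 1 this solution is cylindrical, a contradiction.

\bigskip\centerline{REFERENCES}

\medskip\noindent [A] A. D. Alexandroff, {\it Sur les th\'eor\`emes d'unicit\'e pour les surfaces ferm\'ees}, Dokl. Akad. Nauk SSSR 22 (1939), 99--102.

\medskip\noindent [AV] G. M. Adel'son-Vel'skii, {\it Generalization of a geometrical theorem of S. N. Bernstein}, Dokl. Akad. Nauk SSSR 49 (1945).

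\medskip\noindent [B] S. Bernstein, {\it \"Uber ein geometrisches Theorem und seine Anwendung auf die partiellen Differentialgleichungen vom elliptischen Typus}, Math. Z. 26 (1927), 551--558.

\medskip\noindent [BGL] I. Birindelli, G. Galise, F. Leoni, {\it Liouville theorems for a family of very degenerate elliptic non linear operators}, arXiv:1705.05346.

\medskip\noindent [C] E. Caneti, {\it Unbounded solutions with decaying gradient for uniformly elliptic equations in $\R^3$}, arXiv:2612.20067.

\medskip\noindent [CC] L. Caffarelli, X. Cabr\'e, {\it Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., Providence, R.I., 1995.

\medskip\noindent [CIL] M. G. Crandall, H. Ishii, P.-L. Lions, {\it User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\medskip\noindent [FV] F. Ferrari, A. Vitolo, {\it Regularity properties for a class of non-uniformly elliptic Isaacs operators}, arXiv:1906.09778.

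\medskip\noindent [H] E. Hopf, {\it On S. Bernstein's theorem on surfaces $z(x,y)$ of nonpositive curvature}, Proc. Amer. Math. Soc. 1 (1950), 80--85.

\medskip\noindent [HL] F. R. Harvey, H. B. Lawson, Jr., {\it Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. 62 (2009), 396--443.

\medskip\noindent [HNY] Q. Han, N. Nadirashvili, Y. Yuan, {\it Linearity of homogeneous order-one solutions to elliptic equations in dimension three}, Comm. Pure Appl. Math. 56 (2003), 425--432.

\medskip\noindent [IL] H. Ishii, P.-L. Lions, {\it Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.

\medskip\noindent [K] S. Kim, {\it Singular solutions for fully nonlinear elliptic PDE: four dimensions suffice}, arXiv:2612.22467.

\medskip\noindent [M] E. J. Mickle, {\it A remark on a theorem of Serge Bernstein}, Proc. Amer. Math. Soc. 1 (1950), 86--89.

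\medskip\noindent [N] L. Nirenberg, {\it On nonlinear elliptic partial differential equations and H\"older continuity}, Comm. Pure Appl. Math. 6 (1953), 103--156.

\medskip\noindent [NTV] N. Nadirashvili, V. Tkachev, S. Vl\u adu\c t, {\it A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012), 1589--1597.

\medskip\noindent [NV1] N. Nadirashvili, S. Vl\u adu\c t, {\it Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

\medskip\noindent [NV2] N. Nadirashvili, S. Vl\u adu\c t, {\it Homogeneous solutions of fully nonlinear elliptic equations in four dimensions}, arXiv:1201.1022.

\medskip\noindent [S] M. V. Safonov, {\it Unimprovability of estimates of H\"older constants for solutions of linear elliptic equations with measurable coefficients}, Math. USSR-Sb. 60 (1988), 269--281.

\medskip\noindent [V] A. Vitolo, {\it Lipschitz estimates for partial trace operators with extremal Hessian eigenvalues}, Adv. Nonlinear Anal. 11 (2022).

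\end{document}
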